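# Fisher's critical exponents for the Ising model and for percolation with columnar disorder

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the bulk critical behaviour of two planar models whose parameters are random but constant along columns. For the McCoy–Wu Ising model, with any bounded disorder, the spontaneous magnetization vanishes as $(\tau_c-\tau)^{\beta+o(1)}$ with $\beta=(3-\sqrt5)/2$. Averaged critical correlations decay as $x^{-\beta+o(1)}$ across the columns and as $(\log y)^{-\beta+o(1)}$ along them. This proves predictions of D. S. Fisher. We prove the same exponents for Bernoulli percolation with strong but bounded columnar disorder, including brochette percolation with strongly reinforced columns.

## 1. Introduction

Duminil-Copin, Hilário, Kozma and Sidoravicius [DHKS] ask how one-dimensional inhomogeneities shift the critical point of a planar model, and how they change the order of its phase transition. They prove that the critical point of brochette percolation shifts. This paper addresses the second question.

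**Predictions.** The question goes back to McCoy and Wu [MW]. Using a non-rigorous renormalization, Fisher [F] predicted an "infinite-randomness" transition for their Ising model. Its correlation-length exponent is $2$, vertical lengths are exponential in the square root of horizontal ones, and the order-parameter exponent is
$$\beta=\frac{3-\sqrt5}{2}.$$
Juhász and Iglói [JI] predicted the same behaviour for percolation with strong enough disorder.

**Previous results.** Rigorous work on these models and their relatives establishes the existence of phases and shifts of the critical point [CK, KSV, HSST, DHKS, BSSS]. For Ising systems, boundary magnetizations and spectral gaps have been expressed through random walks [IR, J]. Comets, Giacomin and Greenblatt [CGG] analyse a continuum approximation of the McCoy–Wu free energy, and stress that this gives no result on the transition of the model itself. Collin, Giacomin and Hu [CGH] confirm Fisher's fixed point for a different system, the one-dimensional random-field chain. To my knowledge, no bulk critical exponent has been proved for either planar model.

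### Results

We use the lattice $(2\mathbb Z)^2$, with dual $(2\mathbb Z+1)^2$. *Column* $j\in\mathbb Z$ consists of the edges whose midpoint has abscissa $j$. Thus primal edges are vertical in even columns and horizontal in odd columns.

All primal edges in column $j$ have parameter $p_j$. Under $\mathbb P$, the $p_j$ are independent, their law depends only on the parity of $j$, and for some $K\ge1$,
$$e^{-K}\le p_j\le 1-e^{-K}.$$
Given $(p_j)$, let $\phi$ be the wired random-cluster measure with cluster weight $Q\in\{1,2\}$. For $Q=1$ this is Bernoulli percolation. For $Q=2$ it represents the Ising model with couplings $L_j$ given by $p_j=1-e^{-2L_j}$. Put
$$\theta=\mathbb E\,\phi(0\leftrightarrow\infty),\qquad \pi_n=\mathbb E\,\phi\big(0\leftrightarrow\{(x,y):|x|\ge n\}\big).$$
For $Q=2$, $\theta$ is the spontaneous magnetization. For an interval $I$ of columns, $S(I)$ denotes the logarithm of the vertical correlation length of that strip (see Section 2).

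**Theorem 1.** *Each law of the disorder has a drift $\mu\in\mathbb R$ and a strength $\sigma\ge0$ such that the following hold whenever $\sigma>0$.*

**(a)** *$\theta>0$ if and only if $\mu>0$, and $\theta=\mu^{\beta+o(1)}$ as $\mu\downarrow0$.*

**(b)** *If $\mu=0$, then as $x,y\to\infty$,*
$$\mathbb E\,\phi(0\leftrightarrow(x,0))=x^{-\beta+o(1)},\qquad \mathbb E\,\phi(0\leftrightarrow(0,y))=(\log y)^{-\beta+o(1)}.$$

**(c)** *Fix $\eta>0$. If $|\mu|\le n^{-1/2-\eta}$, then $\pi_n=n^{-\beta/2+o(1)}$. If $\mu\le-n^{-1/2+\eta}$, then $\pi_n=O(n^{-r})$ for every $r$.*

**(d)** *If $\mu=0$, then $S([0,n])/\sqrt n$ converges in law to $\sigma\max_{[0,1]}|B|$, where $B$ is a Brownian motion.*

*The error terms are uniform over laws with $K$ and $1/\sigma$ bounded.*

To identify $\mu$ and $\sigma$, set
$$\xi_j=-\log(1-p_j)\quad(j\text{ even}),\qquad \xi_j=\log\frac{p_j}{p_j+Q(1-p_j)}\quad(j\text{ odd}),$$
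and let $\bar\mu=\frac12\mathbb E(\xi_0+\xi_1)$ and $\bar\sigma^2=\frac12\operatorname{Var}(\xi_0+\xi_1)$.

**Theorem 2.** *If $Q=2$, then $\mu=\bar\mu$ and $\sigma=\bar\sigma$. If $Q=1$, then $|\mu-\bar\mu|+|\sigma-\bar\sigma|\le CK^{0.99}$ for an absolute constant $C$.*

**Corollary 3 (McCoy–Wu model).** *Consider the Ising model at temperature $\tau$ with independent column energies $E_j$. Suppose they lie in a compact subset of $(0,\infty)$, their law depends only on the parity of $j$, and they are not all deterministic. Let $\tau_c$ solve*
$$\mathbb E\big[2E_0/\tau+\log\tanh(E_1/\tau)\big]=0.$$
*The spontaneous magnetization vanishes for $\tau\ge\tau_c$, is positive for $\tau<\tau_c$, and equals $(\tau_c-\tau)^{\beta+o(1)}$ as $\tau\uparrow\tau_c$. Statements (b)–(d) hold, with $\mu\asymp\tau_c-\tau$ near $\tau_c$.*

In brochette percolation, each column of vertical edges independently has parameter $p$ with probability $\rho$. All other edges have parameter $q$.

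**Corollary 4 (brochette percolation).** *For each $\rho_0\in(0,1)$ there is $p_0<1$ with the following property. Fix $p\in(p_0,1)$ and let $q_c=\inf\{q:\theta(p,q,\rho_0)>0\}$. Then $\theta(p,q_c,\rho_0)=0$, and*
$$\theta(p,q_c,\rho)=(\rho-\rho_0)^{\beta+o(1)}\quad\text{as }\rho\downarrow\rho_0 .$$
*Statements (b)–(d) hold, with $\mu\asymp\rho-\rho_0$ near $\rho_0$.*

The Ising result covers arbitrarily weak disorder. For percolation, I prove $\sigma>0$ only for strong disorder, and Corollary 4 crosses the critical surface by varying $\rho$ rather than $q$.

**Method.** We show that $S(I)$ is, up to a small error, the largest rise of a Brownian motion over $I$. Its dual counterpart is the largest fall of the same motion. For $Q=2$ this follows from free fermions (Section 3). For $Q=1$ there is no formula, so we prove inequality versions of Fisher's decimation rule and construct the Brownian motion from them (Section 4). Planarity then reduces connection probabilities to a Brownian persistence problem solved by Cheliotis [C] (Section 5). The relation of that problem to Fisher's renormalization is due to [LMF].

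**Conventions.** We use FKG, duality and comparison of boundary conditions freely [G]. For $Q=1$, the constants in Sections 2–4 do not depend on the law or on $K$, except in Lemma 7. Elsewhere they may depend on bounds for $K$ and $1/\sigma$. "With overwhelming probability" (w.o.p.) means with $\mathbb P$-probability $1-O(n^{-r})$ for every $r$. Heights of rectangles are rounded to rows of the relevant lattice. We write $I<J$ if $I$ lies entirely to the left of $J$.

## 2. Strips

Fix the parameters and an integer interval $I$ with $|I|\le n$, where $n\ge2$. Consider the probability of an open vertical crossing of $I\times[0,T]$ under three measures:

- $v_I(T)$, for the free measure on the infinite strip over $I$;
- $v_I^0(T)$, for the free measure on the rectangle;
- $v_I^1(T)$, for the rectangle with its top and bottom rows wired together and its sides free.

Then $v^0_I\le v_I\le v^1_I\le 4^nv^0_I$. Define
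$$h(I)=-\lim_{T\to\infty}T^{-1}\log v_I(T),\qquad S(I)=\max\{0,-\log h(I)\}.$$
If $I$ contains no even integer, then $S(I)=0$. Define $h^*$ and $S^*$ in the same way for the dual model. Both $S$ and $S^*$ are increasing in $I$. Every statement in this section has a dual version.

Some pair of bottom and top vertices is connected with probability at least $v_I(T)/n^2$. Reflection and FKG give $v_I(2kT)\ge(v_I(T)/n^2)^{2k}$, so the limit exists. Successive conditioning gives $v_I(kT)\le v^1_I(T)^k$. Therefore
$$v_I(T)\le n^2e^{-h(I)T},\qquad v_I^1(T)\ge e^{-h(I)T}.\tag{1}$$

We also have
$$v^0_I(T)\ge cn^{-2}e^{-h(I)(T+4)}.\tag{2}$$
For $Q=1$ this follows from (1). For $Q=2$, concavity of the magnetization in a nonnegative field [GHS] gives, for spins on any finite graph $G$,
$$\langle s_gs_z\rangle_G\le\sum_u L_{gu}\langle s_us_z\rangle_{G\setminus g}.$$
Contract the bottom and top rows of a rectangle of height $T+4$ to vertices $g$ and $g'$. Applying the inequality at both gives $v^1_I(T+4)\le2\langle s_gs_{g'}\rangle\le Cn^2v_I^0(T)$, which proves (2).

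**Lemma 5.** *Let $R$ be a rectangle over $I$ of height $T\ge2$. Then*
$$\phi(R\text{ has no open vertical crossing})\le Cn^2Te^{-S(I)},\tag{3}$$
$$\phi(R\text{ has two open vertical crossings not connected in }R)\le \exp\big(Cn-Te^{-S^*(I)}\big).\tag{4}$$

*Proof.* For (3), we may assume $k=\lfloor e^{S(I)}/T\rfloor\ge1$. Stack translates $R_0,R_1,\dots$ of $R$. Let $F_i$ be the event that $R_i$ is not crossed vertically but $R_{i+1}\cup\dots\cup R_{i+k}$ is. By (2) and comparison of boundary conditions,
$$\phi(F_i)\ge cn^{-2}\phi(R\text{ is not crossed}).$$
The events $F_0,\dots,F_k$ are disjoint, and (3) follows.

On the event in (4), a dual vertical crossing of height $T-2$ runs between the two open crossings. Its cluster in the dual rectangle has no dual-open edge leaving through a lateral side. Condition on all dual edges outside the dual rectangle, and on all its clusters that do have such an edge. What remains is a subgraph whose boundary condition wires only top and bottom vertices. By (1), it is crossed with probability at most $4^nn^2e^{-h^*(I)(T-2)}$. ∎

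We will use two consequences. Here $d$ and $d_i$ must exceed a large constant times the logarithm of the widths involved.

**Circuit rule.** Suppose $I_-<I_+$ are subintervals of $I$, with $S(I_\pm)\ge t+d$ and $S^*(I)\le t-d$. With probability at least $1-4e^{-d/2}$, an open circuit in $I\times[-3e^t,3e^t]$ surrounds all points between $I_-$ and $I_+$ with $|y|<e^t$.

To see this, apply (3) to $I_\pm\times[-2e^t,2e^t]$. Then apply (4) to $I\times[e^t,2e^t]$ and its reflection.

**Chain rule.** Let $I_0\subset I_1\subset\cdots$ and $t_0\le t_1\le\cdots$ be finite or infinite sequences with $S(I_i)\ge t_i+d_i$ and $S^*(I_{i+1})\le t_i-d_i$. With probability at least $1-2\sum_i e^{-d_i/2}$, one open cluster meets $I_0\times\{0\}$ and reaches every height $e^{t_i}$.

Here we apply (3) to $I_i\times[0,e^{t_i}]$ and (4) to $I_{i+1}\times[0,e^{t_i}]$.

## 3. Potentials

A *potential* assigns to each interval $I$ a number $X(I)$ depending only on $(p_j)_{j\in I}$. We require that the rule be invariant under even translations, that $X(\emptyset)=0$, and that $|X(\{j\})|\le CK$.

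The *defect* $\Delta_n$ is the largest of the quantities
$$|X(I\cup J)-X(I)-X(J)|,\qquad \Big|S(H)-\max_{M\subset H}X(M)\Big|,\qquad\Big|S^*(H)+\min_{M\subset H}X(M)\Big|,\tag{5}$$
taken over intervals in $[-n,n]$, with $I$ and $J$ disjoint and adjacent. The potential has *order* $\kappa$ if
$$\|\Delta_n\|_{L^r(\mathbb P)}\le C_rKn^\kappa\quad\text{for all }r\text{ and }n.$$
Write $Y_k=X([0,2^k-1])$.

**Lemma 6.** *Suppose $X$ has order $\kappa\in(0,1)\setminus\{1/2\}$. There is $\mu$ such that*
$$|2^{-k}\mathbb EY_k-\mu|\le CK2^{(\kappa-1)k},\qquad \big\|X(I)-\mu|I|\big\|_r\le C_rK|I|^{\max(\kappa,1/2)}.$$
*If $\kappa<1/2$, there is also $\sigma\ge0$ such that*
$$\big|(2^{-k}\operatorname{Var}Y_k)^{1/2}-\sigma\big|\le CK2^{(\kappa-1/2)k}.$$

*Proof.* For $k\ge1$,
$$Y_{k+1}=Y_k+Y_k'+Z_k,\qquad\|Z_k\|_r\le C_rK2^{\kappa k},\tag{6}$$
where $Y'_k$ is an independent copy of $Y_k$. Summing geometric series gives both limits and their rates.

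Put $Z_0=Y_1$. By iterating (6), $Y_k-\mathbb EY_k$ is a sum, over $i<k$, of $2^{k-i-1}$ independent centred copies of $Z_i$. The Marcinkiewicz–Zygmund inequality bounds its norm by $C_rK\sum_{i<k}2^{(k-i)/2+\kappa i}$.

Any interval is a union of aligned dyadic intervals whose lengths first increase and then decrease, with each length used at most twice. Joining them from the two ends adds a geometric series of defects. ∎

For a continuous function $f$, let
$$f^\uparrow(I)=\max\{f(y)-f(x):x\le y\text{ in }I\},\qquad f^\downarrow=(-f)^\uparrow.$$
For a real interval $I$, we read $S(I)$ as $S(I\cap\mathbb Z)$.

**Lemma 7.** *Suppose $X$ has order $0.45$ and $\sigma>0$. The parameters can be coupled with a two-sided Brownian motion $B$ so that, with $W(x)=\sigma B(x)+\mu x$, w.o.p.*
$$|S(I)-W^\uparrow(I)|+|S^*(I)-W^\downarrow(I)|\le n^{0.497}\quad\text{for all }I\subset[-n,n].\tag{7}$$

*Proof.* For each $k\ge1$, cut $[2^k,2^{k+1})$ into $2^{\lfloor k/50\rfloor}$ equal blocks. Up to $n$ there are $O(n^{0.02})$ blocks, each of length $O(n^{0.98})$. The centred values of $X$ on the blocks are independent. Embed them successively in $\sigma B$ by Skorokhod's method.

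The time increments are independent. By Lemma 6, for a block of length $b$ the increment has mean $b+O(b^{0.95})$ and $L^r$-norm $O(b)$. Hence the embedding times differ from the block endpoints by $O(n^{0.99})$ in every $L^r$. By the Brownian modulus of continuity, this costs at most $n^{0.496}$ w.o.p.

Incomplete blocks cost at most $n^{0.491}$ w.o.p. The defects and the errors in the block means total at most $n^{0.471}$ w.o.p. Treat the negative axis in the same way, independently. Then w.o.p.
$$X([a,b])=W(b)-W(a)+O(n^{0.496})\quad\text{for all }[a,b]\subset[-n,n],$$
and (5) gives (7). ∎

We will construct a potential of order $0.45$ for each model. The numbers $\mu,\sigma$ in Theorem 1 are those of Lemma 6.

### The Ising potential

**Proposition 8.** *For $Q=2$, the potential $X(I)=\sum_{j\in I}\xi_j$ has $\Delta_n\le C\log(2n)$.*

This proves Theorem 2 for $Q=2$. Related gap estimates for the quantum chain appear in [IR, J].

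*Proof.* Duality replaces $\xi_j$ by $-\xi_j$, so it suffices to treat $S$. Since $\xi_j$ is positive for even $j$ and negative for odd $j$, we may assume $I=[a,b]$ has even endpoints. Let $w$ be the number of spins in a row.

We use the standard diagonalization of the transfer matrix with free sides [K, SML]. Put $\tanh\alpha_j=e^{-2L_j}$ for even $j$, and $\alpha_j=L_j$ for odd $j$. On $\mathbb C^{2w}$, let $A_j$ act as $\alpha_j\left(\begin{smallmatrix}0&i\\-i&0\end{smallmatrix}\right)$ on coordinates $j-a+1$ and $j-a+2$, and as zero elsewhere. Let $A_e$ and $A_o$ be the sums of the $A_j$ over even and odd $j$. The positive matrix
$$U=e^{A_e}e^{2A_o}e^{A_e}$$
has eigenvalues $e^{\pm\gamma_k}$, with $0<\gamma_1\le\dots\le\gamma_w$. The eigenvalues of the transfer matrix are proportional to $\exp(\frac12\sum_k\pm\gamma_k)$. The eigenvectors with a single minus sign are odd under spin flip.

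Spin correlations thus decay at rate at least $\gamma_1$ per row, so $2h(I)\ge\gamma_1$. Conversely, let $f$ be an odd eigenfunction of the row-to-row Markov chain with eigenvalue $e^{-\gamma_1}$. If no cluster joins heights $0$ and $T$, flipping the clusters that meet height $T$ changes the sign of $f$ on that row only. Hence $e^{-\gamma_1T/2}\langle f^2\rangle\le\|f\|_\infty^2v_I(T)$, and so $2h(I)=\gamma_1$.

Expanding the exponentials gives
$$U-1=2\cosh A_e\,(\tanh A_e+\tanh A_o)\,\cosh A_o\,e^{A_o}e^{A_e}.$$
The matrices $A_e$ and $A_o$ have bounded norm. Thus $\gamma_1$ is comparable to the least singular value of $\tanh A_e+\tanh A_o$.

After sorting coordinates by parity, this matrix is $\left(\begin{smallmatrix}0&D\\D^\dagger&0\end{smallmatrix}\right)$ with $D$ bidiagonal. The diagonal entries of $D$ have moduli $e^{-\xi_j}$ ($j$ even), and the off-diagonal ones have moduli $e^{\xi_j}$ ($j$ odd). The nonzero entries of $D^{-1}$ therefore have moduli $e^{X([i,k])}$, with $i\le k$ even. Since $\|D^{-1}\|$ lies between its largest entry and $w$ times that entry, the claim follows. ∎

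## 4. The percolation potential

In this section $Q=1$, so $v=v^0=v^1$. Closing one row of vertical edges prevents a crossing, which gives $S(I),S^*(I)\le2K|I|$.

In Sections 4.1 and 4.2 the parameters are arbitrary and fixed. All intervals lie in one interval $H_0$ of length $n\ge2$.

### 4.1 Three inequalities

Define the *excess* $e_s(I)=(S(I)-s)_+$.

**Proposition 9.** *With $\ell=C\log(Kn)$, the following hold. They also hold with $S$ and $S^*$ exchanged.*

**(A1)** *If $I,J$ are disjoint and adjacent, then $S(I\cup J)\le S(I)+S(J)+\ell$.*

**(A2)** *If $I,J\subset H$ are disjoint, then $S(H)\ge S(I)+S(J)-S^*(H)-\ell$.*

**(A3)** *If $0<s\le S^*(H)$, then $H$ contains an $s$-cut. This means a nonempty interval $M$ with $S^*(M)\ge s-\ell$ such that, for every interval $H'$ meeting $M$,*
$$e_s(H')\le e_s(I)+e_s(J)+\ell,$$
*where $I$ and $J$ are the possibly empty parts of $H'$ to the left and right of $M$.*

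*Proof.* By duality it suffices to prove one version of each statement.

**Proof of (A2).** Choose $T\asymp Kne^{S^*(H)}$ so that the bound (4) for $H$ is at most $e^{-2Kn}\le e^{-S(I)-S(J)}$. Call $i$ *good* if both of the following hold:

- at least one of $I$ and $J$ is crossed vertically between heights $(i-1)T$ and $(i+1)T$;
- all open vertical crossings of $H\times[iT,(i+1)T]$ are connected in that rectangle.

By Lemma 5 and the independence of $I$ and $J$, the probability that $i$ is bad is at most $\delta=Cn^4T^2e^{-S(I)-S(J)}$.

If $\delta>1/2$, then $\min(S(I),S(J))\le S^*(H)+\ell$, and monotonicity gives (A2). Otherwise let $k=\lfloor1/(2\delta)\rfloor$. When $1,\dots,k$ are all good, their crossings join up. So $v_H(kT)\ge1/2$, and (1) gives $h(H)\le C\delta\log n/T$. This is (A2).

**A well-connected subinterval.** We prove the dual version of (A3). Let $0<s\le S(H)$ and $T=2\lceil e^s\rceil$. We claim that there is $M=[x,y]\subset H$, with even endpoints and $S(M)\ge s-\ell$, such that

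> $(\ast)$ if $|t_1-t_2|\le T$, the vertices $(x,t_1)$ and $(y,t_2)$ are connected in $M\times[t_1-5T,t_1+5T]$ with probability at least $n^{-C}$.

By (1), $v_H(T)\ge e^{-4}$. A crossing has at most $n^2$ possible horizontal extents. So for some $M_0\subset H$ with even endpoints,
$$\phi\big(M_0\times[0,T]\text{ has an open vertical crossing touching both sides}\big)\ge e^{-4}n^{-2}.\tag{8}$$
By (1) again, $v_{M_0}(8T)\ge\alpha:=(en)^{-32}$.

Among the subintervals of $M_0$ that are empty or have even endpoints, choose $M$ maximizing $v_M(8T)-\alpha|M|/(4n)$. Then $v_M(8T)\ge\alpha/2$. Thus $M=[x,y]$ is nonempty, and $S(M)\ge s-\ell$ by (1). Moreover, deleting the leftmost or rightmost line of vertices lowers $v_M(8T)$ by at least $\alpha/(4n)$.

We deduce that
$$\phi\big((x,0)\text{ is connected to height }4T\text{ in }M\times[-4T,4T]\big)\ge\alpha/(8n).\tag{9}$$
This is immediate if $x=y$. Otherwise, with probability at least $\alpha/(4n)$, the rectangle $M\times[0,8T]$ has an open vertical crossing while $[x+2,y]\times[0,8T]$ has a dual horizontal crossing. By reflection, at the cost of a factor $2$, we may require the dual crossing to start below height $4T$.

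Condition on the lowest dual crossing, and let $(x+1,t)$, with $t<4T$, be its starting point. The open crossing must use the edge with midpoint $(x,t)$. It must then join $(x,t+1)$ to height $8T$ above the dual crossing, where the edges are unconditioned. Translating vertically gives (9). The same bound holds for $(y,0)$.

To prove $(\ast)$, take the paths given by (9) from $(x,t_1)$ and $(y,t_2)$. With $t=\max(t_1,t_2)$, both cross $M\times[t,t+T]$ vertically. By (8), this rectangle has an open horizontal crossing with probability at least $e^{-4}n^{-2}$. That crossing meets both paths, and FKG gives $(\ast)$.

**Proof of the dual of (A3).** Replacing $H'$ by $H'\cup M$, we may assume $H'=I\cup M\cup J$. Put $a=\max(S^*(I),s)$ and $b=\max(S^*(J),s)$. By symmetry assume $a\ge b$. We must show that
$$S^*(H')\le a+b-s+\ell.\tag{10}$$

A rectangle over an interval has no dual vertical crossing exactly when it is *traversed*: an open path, made of edges in the interval's columns, passes from the left of all its odd columns to the right of them. Traversals of $I$ end at abscissa $x$, and traversals of $J$ start at abscissa $y$. If an interval has no odd column, a single vertex counts as a traversal.

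Let $T_a=Ce^a\log n$ and $T_b=Ce^b\log n$. By (1), each of $I\times[0,T_a]$ and $J\times[0,T_b]$ is traversed with probability at least $1/2$. Now reveal three independent sets of edges in turn.

1. Reveal $I$. With probability at least $1/2$ we find a traversal in $[0,T_a]$. Let $(x,t_1)$ be its endpoint.
2. Reveal $J$. By a union bound and vertical translation invariance, with probability at least $ce^s/T_b$ we find a traversal of height at most $T_b$ that starts within vertical distance $T$ of $t_1$.
3. Reveal $M$. By $(\ast)$, the two traversals are joined with probability at least $n^{-C}$.

So a fixed rectangle over $H'$ of height $CT_a$ is traversed with probability at least $n^{-C}e^s/T_b$. By (1), this probability is at most $CT_ah^*(H')$. This proves (10).

**Proof of the dual of (A1).** For adjacent $I$ and $J$, their traversals end and start on the same vertical line. Repeat the last argument with $M$ empty and $s=T=0$. ∎

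### 4.2 Construction of the potential

For $s>0$, let $m_H(s)$ be the largest $k$ such that $H$ contains intervals
$$I_1<J_1<I_2<\dots<J_{k-1}<I_k\qquad\text{with }S(I_i)\ge s,\quad S^*(J_i)\ge s.$$
Set $m_H(s)=0$ if $S(H)<s$. Define $m^*_H$ by exchanging $S$ and $S^*$. Both functions are nonincreasing, and $|m_H-m_H^*|\le1$. Define
$$X(H)=\int_0^\infty\big(m_H(s)-m^*_H(s)\big)\,ds.$$

Fix $\Gamma\ge2\ell$. Call an interval *mixed* if both $S$ and $S^*$ are at least $\Gamma/2$ on it. Let $N-1$ be the largest number of disjoint mixed intervals in $H_0$. Note that $m_H(s)\le N$ for $s\ge\Gamma/2$.

**Proposition 10.** *For intervals in $H_0$, all three quantities in (5) are at most $C(\Gamma+\ell N^2)$.*

*Proof.* We use an analogue of the truncated variation of a path [Ł]. Let
$$u_H(s)=\max_{\mathcal F}\sum_{I\in\mathcal F}(S(I)-s),$$
where $\mathcal F$ ranges over families of disjoint subintervals of $H$. This function is continuous and vanishes for large $s$. For adjacent $I$ and $J$, at most one member of a family meets both, so (A1) gives
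$$0\le u_{I\cup J}(\Gamma)-u_I(\Gamma)-u_J(\Gamma)\le\Gamma+\ell.\tag{11}$$
We drop the subscript $H$ in Steps 1–3.

**Step 1: for $s\ge\Gamma$, an optimal family has fewer than $2N$ members.**

Every member has $S\ge s$. Let $I,J$ be consecutive members, and let $G$ be their convex hull. Optimality gives $S(G)\le S(I)+S(J)-s$. By (A2), $S^*(G)\ge s-\ell$, so $G$ is mixed. Pairing consecutive members proves the claim.

**Step 2: for $\Gamma\le s<t$, we have $u(s)-u(t)\ge(t-s)m(t)-C\ell N$.**

Assume $k=m(t)\ge1$. Take an alternating sequence as in the definition of $m(t)$, and choose a $t$-cut in each $J_i$. Delete these cuts from the members of an optimal family at level $t$.

For two families of disjoint intervals, the number of intersecting pairs is at most the sum of the sizes of the families. So the total excess $\sum e_t$ falls by at most $3\ell N$.

Discard the pieces with $S<t$. The cuts divide $H$ into $k$ components. In each component that has no piece left, add the corresponding $I_i$. The new family has at least $k$ members and satisfies $\sum(S-t)\ge u(t)-3\ell N$. Evaluating it at level $s$ proves the claim.

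**Step 3: for $\Gamma\le s<t$, we have $u(s)-u(t)\le(t-s)m(s-\ell)+C\ell N$.**

Let $M_1$ be an $s$-cut in $H$ whose right endpoint is leftmost. Consider the $s$-cuts in $H$ that lie to its right and are separated from it by an interval with $S<s$. Let $M_1'$ be one whose right endpoint is rightmost, or $M_1'=M_1$ if there is none. Call the hull of $M_1\cup M_1'$ a *wall*. Repeat to the right of this wall, for as long as cuts remain.

We obtain $r\ge0$ walls and complementary, possibly empty, intervals $G_0,\dots,G_r$. They have three properties.

- No $G_i$ contains an $s$-cut. By (A3), $S^*(G_i)<s$.
- By the choice of $M'_i$, the interval between $M_i$ and $M_{i+1}$ has $S\ge s$. These $r-1$ intervals, together with whichever of $G_0,G_r$ have $S\ge s$, are separated by the cuts $M_i$. Hence $r\le N+1$, and at most $m(s-\ell)$ of the $G_i$ have $S\ge s$.
- Deleting a wall from an interval lowers the total excess $\sum e_s$ by at most $2\ell$. Indeed, enlarge the interval to contain the wall and delete $M_i$ and $M_i'$. The part between them has excess zero.

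Delete the walls from an optimal family at level $s$, and discard the pieces with $S<s$. This loses $O(\ell N)$ and leaves $O(N)$ pieces. Now merge the pieces within each $G_i$, two at a time, by taking hulls. Since $S^*(G_i)<s$, (A2) shows that each merger loses at most $\ell$.

The final family has at most $m(s-\ell)$ members and satisfies $\sum(S-s)\ge u(s)-C\ell N$. Evaluating it at level $t$ proves the claim.

**Step 4: additivity.**

The function $m_H$ has at most $N$ jumps above $\Gamma/2$. Sum Step 2 over the intervals on which $m_H$ is constant, and Step 3 over those on which $m_H(\cdot-\ell)$ is constant. This gives
$$u_H(\Gamma)=\int_\Gamma^\infty m_H(s)\,ds+O(\ell N^2).$$
The same holds for the dual quantity $u^*_H$. Therefore
$$X(H)=u_H(\Gamma)-u_H^*(\Gamma)+O(\Gamma+\ell N^2),$$
and (11) bounds the first quantity in (5).

**Step 5: recovering $S$.**

Since $m_M-m_M^*\le\mathbf 1_{\{s\le S(M)\}}$, we have $X(M)\le S(H)$ for every $M\subset H$.

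For the converse, assume $S(H)>0$. The dual of (A3), at level $S(H)$ and with $H'=M$, gives an interval $M\subset H$ with
$$S(M)\ge S(H)-\ell,\qquad S^*(M)\le S(H)+\ell.$$

We now trim $M$. A *left trim* uses an $s$-cut in $M$, with $\Gamma\le s<S(M)-\ell$, such that the part of $M$ to its left has $S<s$. It replaces $M$ by the part to the right of the cut. By (A3), this lowers $S(M)$ by at most $\ell$. Right trims are defined symmetrically. Trim for as long as possible, always using a trim that removes as much as possible on its side.

Two successive left trims together remove an interval with $S\ge\Gamma$. Otherwise the second cut would have been available, and better, at the first trim. The removed interval also contains a cut, so it is mixed. Hence there are at most $4N$ trims, and the final $M$ has $S(M)\ge S(H)-C\ell N$.

For $\Gamma\le s<S(M)-\ell$, we claim that
$$m_M(s-\ell)\ge m^*_M(s)+1.$$
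This is clear if $m_M^*(s)=0$. Otherwise take an alternating sequence realizing $m^*_M(s)$, and replace its first and last intervals by $s$-cuts inside them. No trim is possible, so the part of $M$ before the first cut and the part after the last cut both have $S\ge s$. Appending them proves the claim.

For all other $s\ge\Gamma$, the difference $m_M(s-\ell)-m_M^*(s)$ is at least $-1$. It is nonnegative once $s>S(H)+\ell$. Shifting the argument of $m_M$ by $\ell$ changes its integral over $[\Gamma,\infty)$ by at most $\ell N$. Integrating gives
$$X(M)\ge S(H)-2\Gamma-C\ell N.$$
The statement for $S^*$ is symmetric. ∎

### 4.3 Random parameters

**Proposition 11.** *The potential $X$ has order $0.45$, with absolute constants.*

*Proof.* Let $(\mathrm B_\psi)$ be the statement that
$$\|\min(S(I),S^*(I))\|_r\le C_rK|I|^\psi\quad\text{for all }I\text{ and }r.$$
The bound $S(I)\le2K|I|$ gives $(\mathrm B_1)$.

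Assume $(\mathrm B_\psi)$, and let $\kappa<\psi$ satisfy $\kappa>2(1-\kappa/\psi)$. Apply Proposition 10 on $[-n,n]$ with $\Gamma=2\ell+2Kn^\kappa$. For any $\varepsilon>0$, Markov's inequality and a union bound show that w.o.p. every mixed interval has length at least $n^{\kappa/\psi-\varepsilon}$. Since $N\le 2n+2$ always, $\|N\|_r\le C_rn^{1-\kappa/\psi+\varepsilon}$. As $\ell\le CK\log(2n)$, it follows that $X$ has order $\kappa$.

Conversely, suppose $X$ has order $\kappa$. Whatever the sign of $\mu$, for $I\subset[-n,n]$ we have
$$\min(S(I),S^*(I))\le\Delta_n+\max_{M\subset I}\big|X(M)-\mu|M|\big|.$$
Lemma 6 and a union bound, with $r$ large, give $(\mathrm B_\psi)$ for every $\psi>\max(\kappa,1/2)$. Therefore
$$(\mathrm B_1)\Rightarrow\text{order }0.7\Rightarrow(\mathrm B_{0.71})\Rightarrow\text{order }0.53\Rightarrow(\mathrm B_{0.54})\Rightarrow\text{order }0.45.\qquad∎$$

*Proof of Theorem 2 for $Q=1$.* For even $j$, $X(\{j\})=S(\{j\})$ and $h(\{j\})=-\frac12\log p_j$. So $X(\{j\})=\xi_j+O(1)$. The same holds for odd $j$ by duality.

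Let $|I|=n\ge2$. Split $I$ into single columns, using Proposition 10 with $\Gamma=2\ell$ and $N\le n+1$ at each split. This gives
$$\Big|X(I)-\sum_{j\in I}\xi_j\Big|\le Cn^3\log(Kn).\tag{12}$$
For $n=2^k$, Lemma 6 now yields
$$|\mu-\bar\mu|+|\sigma-\bar\sigma|\le CKn^{-0.05}+Cn^3\log(Kn).$$
Take $n\asymp K^{1/4}$. ∎

## 5. Proof of Theorem 1

Let $Q\in\{1,2\}$ and $\sigma>0$, and use the coupling of Lemma 7. Part (d) follows at once, because $B^\uparrow([0,1])$ has the law of $\max_{[0,1]}|B|$ by Lévy's theorem.

Fix $0<\varepsilon<1/2000$. We let $\varepsilon\downarrow0$ at the end. Multiplicative constants, and how large $n$ must be, may depend on $\varepsilon$.

### 5.1 Brownian slopes

A point $x$ is a *$\Gamma$-minimum* of $f$ if it minimizes $f$ on some interval $[a,b]\ni x$ with $f(a),f(b)\ge f(x)+\Gamma$. Define $\Gamma$-maxima symmetrically. We use the following facts about Brownian motion [NP, C].

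The $\Gamma$-minima and $\Gamma$-maxima alternate. They form a discrete set, which shrinks as $\Gamma$ grows. The intervals between them are the *$\Gamma$-slopes*. On an upward slope, $f$ rises by at least $\Gamma$ and $f^\downarrow\le\Gamma$. Downward slopes have the symmetric property.

The *central* slope is the one containing $0$. It is an increasing, left-continuous step function of $\Gamma$. Its length divided by $\Gamma^2$ has an exponential tail.

Let $k(x)$ be the number of times the central slope changes direction as $\Gamma$ runs over $[1,x]$. Cheliotis [C, Theorem 1 and Corollary 1] computed its generating function. His formula gives
$$\mathbb P(k(x)=0)\sim cx^{-\beta},\qquad \mathbb Ez^{k(x)}\le C_zx^{(-3+\sqrt{5+4z})/2}\quad(0<z<1).$$
If there is no change from upward to downward, then $k\le1$, and $\mathbb P(k\le1)\le z^{-1}\mathbb Ez^k$. Taking $z$ small and using scaling and symmetry, we get, for $s_1<s_2$,
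$$\mathbb P(\text{the central slope is upward for all }\Gamma\in[s_1,s_2])\ge c(s_1/s_2)^{\beta+O(\varepsilon)},\tag{13}$$
$$\mathbb P(\text{no change from upward to downward in }[s_1,s_2])\le C(s_1/s_2)^{\beta-O(\varepsilon)}.\tag{14}$$

To absorb the error in (7), we tilt the path. Let
$$g_\pm(x)=\sigma B(x)\pm\int_0^x\Big((1+|y|)^{-1/2-\varepsilon}+n^{-1/2}\mathbf 1_{|y|\le n}\Big)\,dy.$$
The integrand is bounded in $L^2$, uniformly in $n$. By the Cameron–Martin theorem and Hölder's inequality, $\mathbb P(g_\pm\in E)\le C\,\mathbb P(\sigma B\in E)^{1-\varepsilon}$ for every event $E$, and likewise with the two paths exchanged. So (13) and (14) also hold for $g_\pm$.

Put $s_2=n^{1/(2+\varepsilon)}$, let $n^\varepsilon\le s_1<s_2$, and write $D_\Gamma=[-\Gamma^{2+\varepsilon},\Gamma^{2+\varepsilon}]$. W.o.p. the following *regularity* properties hold for all $\Gamma\in[s_1,s_2]$:

- the central $2\Gamma$-slope of $g_\pm$ lies in $D_\Gamma$;
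- every $\Gamma$-slope of $g_\pm$ in $D_\Gamma$ has length at least $\Gamma^{2-\varepsilon}$;
- the left side of (7) is at most $\Gamma^{0.995}$ for all $I\subset D_\Gamma$.

These follow from the exponential tail above, the Brownian modulus of continuity and Lemma 7, by a union bound over dyadic $\Gamma$.

If $\mu\le n^{-1/2}$, then $g_+-W$ is increasing on $[-n,n]$. Across any $\Gamma$-slope in $D_\Gamma$, it increases by at least
$$c\,\Gamma^{2-\varepsilon}\,\Gamma^{-(2+\varepsilon)(1/2+\varepsilon)}\ge\Gamma^{0.998}.\tag{15}$$
If $\mu\ge-n^{-1/2}$, the same holds for $W-g_-$.

### 5.2 Upper bounds

Let $\mathcal B_n$ be the event that there are $t\le\sqrt n$, an interval $I\subset[-n,n]$ and subintervals $I_-<\{0\}<I_+$ of $I$ with
$$S(I)\le t-n^{\varepsilon/2},\qquad S^*(I_\pm)\ge t+n^{\varepsilon/2}.$$
This event depends only on $(p_j)_{|j|\le n}$. On $\mathcal B_n$, the dual circuit rule gives
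$$\phi\Big(\text{the cluster of }0\text{ leaves }(-n,n)\times[-3e^{\sqrt n},3e^{\sqrt n}]\Big)\le4\exp(-n^{\varepsilon/2}/2).\tag{16}$$

**Lemma 12.** *If $\mu\le n^{-1/2}$, then $\mathbb P(\mathcal B_n^c)\le n^{-\beta/2+O(\varepsilon)}$.*

*Proof.* Take $s_1=n^\varepsilon$. By (14), outside an event of the stated probability, regularity holds and the central slope of $g_+$ changes from upward to downward at some $\Gamma\in[s_1,s_2]$.

Let $I\subset D_\Gamma$ be the central slope just after the change. Then $g_+^\uparrow(I)\le\Gamma$. The interval $I$ runs from a $\Gamma$-maximum to a $\Gamma$-minimum. It therefore contains both downward neighbours $I_-$ and $I_+$ of the upward central $\Gamma$-slope. By (15),
$$W^\uparrow(I)\le\Gamma,\qquad W^\downarrow(I_\pm)\ge\Gamma+\Gamma^{0.998}.$$
By regularity, $\mathcal B_n$ holds with $t=\Gamma+\Gamma^{0.996}$. ∎

Together with (16), this gives $\theta\le\pi_n\le n^{-\beta/2+O(\varepsilon)}$ whenever $\mu\le n^{-1/2}$. Thus $\theta=0$ if $\mu\le0$. Taking $n=\lfloor\mu^{-2}\rfloor$ gives the upper bound in (a).

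Now let $\mu=0$. Taking $n=\lfloor(\log y)^2/4\rfloor$ gives the vertical upper bound in (b). For the horizontal bound, take $n=\lfloor x/3\rfloor$. The event $\mathcal B_n$ and its translate by $x$ are independent. Unless both fail, (16) makes the connection superpolynomially unlikely. This gives $x^{-\beta+O(\varepsilon)}$.

Finally, suppose $\mu\le-n^{-1/2+\eta}$. By Lemma 7, w.o.p. $S([-n,n])\le|\mu|n/10$, while $S^*\ge9|\mu|n/10$ on both $[-n,-1]$ and $[1,n]$. The dual circuit rule gives the second assertion of (c).

### 5.3 Lower bounds

Define two increasing events of the edge configuration:

- $\mathrm{Arm}_n$: an open path joins $[-\sqrt n,\sqrt n]\times\{0\}$ to height $e^{\sqrt n}$;
- $\mathrm{Circ}_n$: an open circuit in $\{|y|<e^{\sqrt n}\}$ surrounds $[-n,n]\times[-e^{\sqrt n/3},e^{\sqrt n/3}]$.

**Lemma 13.** *If $n$ is large and $\mu\ge-n^{-1/2-\varepsilon}$, then*
$$\mathbb P\big(\phi(\mathrm{Arm}_n)\ge\tfrac12\big)\ge n^{-\beta/4-O(\varepsilon)},\qquad\mathbb P\big(\phi(\mathrm{Circ}_n)\ge\tfrac12\big)\ge c.$$

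*Proof.* Use Section 5.1 with $n^{1+\varepsilon/2}$ in place of $n$, so that $s_2=\sqrt n$. Choose $s_1$ with $s_1^{2+\varepsilon}=\sqrt n$. By (13), with probability at least $n^{-\beta/4-O(\varepsilon)}$, regularity holds and the central slope of $g_-$ is upward throughout $[s_1,s_2]$.

Let $I_0\subset\dots\subset I_k$ be its successive values. Let $\Gamma_i$ be the last level in $[s_1,s_2]$ at which $I_i$ is central, so that $\Gamma_k=s_2$. By regularity, $I_0\subset[-\sqrt n,\sqrt n]$ and $I_{i+1}\subset D_{\Gamma_i}$. Each step adds length at least $1$, so $k\le n^2$.

We have $g_-^\uparrow(I_i)\ge\Gamma_i$ and $g_-^\downarrow(I_{i+1})\le\Gamma_i$. By (15),
$$W^\uparrow(I_i)\ge\Gamma_i+\Gamma_i^{0.998},\qquad W^\downarrow(I_{i+1})\le\Gamma_i.$$
The chain rule applies with $t_i=\Gamma_i+\Gamma_i^{0.996}$ and $d_i=\Gamma_i^{0.99}$. It gives $\phi(\mathrm{Arm}_n)\ge1/2$.

For the circuit, Brownian scaling shows that with probability at least $c$,
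$$|\sigma B(x)-3x/\sqrt n|\le\sqrt n/10\quad\text{for all }|x|\le3n.$$
Then $W^\downarrow([-3n,3n])\le\sqrt n/5$, and $W$ rises by at least $\sqrt n$ on each of $[-3n,-2n]$ and $[2n,3n]$. Apply Lemma 7 and the circuit rule, with $t=\sqrt n/2$ and $d=\sqrt n/5$. ∎

Assume $\mu\ge-n^{-1/2-\varepsilon}$. Apply Lemma 13 at the scales $n_i=n^{2^{-i}}$, stopping at the last scale $n_k$ above a large constant. There are $O(\log\log n)$ scales.

The path in $\mathrm{Arm}_{n_i}$ meets the circuits of both $\mathrm{Circ}_{n_i}$ and $\mathrm{Circ}_{n_{i+1}}$. So if all these events occur, and the bounded segment $[-n_k,n_k]\times\{0\}$ is open, then the origin is connected to height $e^{\sqrt n}$.

For an increasing event $E$, the event $\{\phi(E)\ge1/2\}$ is increasing in $(p_j)$. Apply Harris's inequality to $\mathbb P$ and FKG to $\phi$. We obtain an increasing event $\mathcal G_n$ of the parameters such that
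$$\mathbb P(\mathcal G_n)\ge n^{-\beta/2-O(\varepsilon)},\qquad \phi\big(\mathrm{Circ}_n,\ 0\leftrightarrow\text{height }e^{\sqrt n}\big)\ge(\log n)^{-C}\ \text{ on }\mathcal G_n.\tag{17}$$
On the event in (17), the origin is connected to the circuit. This proves the lower bound in (c).

**Two-point functions.** Let $\mu=0$. Two points are connected if both are joined to the same circuit.

For $(x,0)$, take $n=x$ and intersect $\mathcal G_n$ with its translate by $x$. Harris's inequality and FKG give the lower bound $x^{-\beta-O(\varepsilon)}$.

For $(0,y)$, take $n=(3\log y)^2$. Since $\phi$ is invariant under vertical translations, the single event $\mathcal G_n$ serves both points. FKG gives the lower bound $(\log y)^{-\beta-O(\varepsilon)}$. This proves (b).

**The infinite cluster.** Let $\mu>0$, and let $n\ge\mu^{-2-\varepsilon}$ be large. Put $I_i=[0,2^in]$. Then $\mu|I_i|\ge|I_i|^{1/2+\varepsilon/5}$. By Lemma 7, w.o.p. we have, for all $i\ge0$,
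$$S(I_i)\ge0.9\,\mu|I_i|,\qquad S^*(I_{i+1})\le0.1\,\mu|I_i|.$$
The chain rule, with $t_i=\mu|I_i|/2$ and $d_i=\mu|I_i|/3$, then gives $\phi([0,n]\times\{0\}\leftrightarrow\infty)\ge1/2$.

Such a path to infinity meets the circuit of $\mathrm{Circ}_n$. Combining this with (17), by Harris's inequality and FKG, gives
$$\theta\ge n^{-\beta/2-O(\varepsilon)}>0.$$
For small $\mu$, take $n=\lceil\mu^{-2-\varepsilon}\rceil$. This proves (a) and completes the proof of Theorem 1. ∎

## 6. Proofs of the corollaries

*Proof of Corollary 3.* Here $L_j=E_j/\tau$. By Theorem 2, $\sigma>0$ and
$$2\mu=\mathbb E\big[2E_0/\tau+\log\tanh(E_1/\tau)\big].$$
This function of $\tau$ has a strictly negative derivative and runs from $+\infty$ to $-\infty$. Both $K$ and $1/\sigma$ are bounded near $\tau_c$, so Theorem 1 applies. At $\tau_c$ there is no infinite cluster, and the connection probabilities in (b) are the spin correlations. ∎

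*Proof of Corollary 4.* Write $p=1-e^{-K}$ and $q=e^{-\alpha K}$. Restrict $\alpha$ and $\rho$ to a compact subinterval of $(0,1)$ with $\rho_0$ in its interior.

Let $F$ be a function of $n$ columns. Then $\partial_\rho\mathbb EF$ is the covariance of $F$ with the number of reinforced columns, divided by $\rho(1-\rho)$. Hence
$$|\partial_\rho\mathbb EF|\le C\sqrt n\,\|F\|_2.$$
Applying this to $Z_k$ in (6) shows that $\partial_\rho(2^{-k}\mathbb EY_k)$ converges uniformly, with error $O(K2^{-0.05k})$. So $\mu$ is $C^1$ in $\rho$. Applying it also to the difference in (12), with $2^k\asymp K^{1/4}$, gives $|\partial_\rho\mu-\partial_\rho\bar\mu|\le CK^{0.99}$.

Together with Theorem 2, this shows that, uniformly as $K\to\infty$,
$$\frac{\mu}{K}\to\frac{\rho-\alpha}{2},\qquad\frac{\partial_\rho\mu}{K}\to\frac12,\qquad\frac{\sigma^2}{K^2}\to\frac{\rho(1-\rho)}2.$$
Fix $K$ large. Theorem 1 then applies uniformly on this parameter range.

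The drift $\mu$ is continuous in $q$. Indeed, (1) expresses $h(I)$ as a uniform limit of continuous functions, so $S$ and $S^*$ are continuous. The numbers $\sup\{s:m_H(s)\ge k\}$ are maxima of minima of finitely many values of $S$ and $S^*$, so $X(H)$ is continuous. Finally, the convergence in Lemma 6 is uniform.

At $\rho=\rho_0$, the drift has opposite signs at the two ends of the range of $q$. Also, $\theta$ is monotone in $q$ and is positive exactly when $\mu>0$. Hence $q_c$ lies in this range, and $\mu(p,q_c,\rho_0)=0$. Since $\partial_\rho\mu>0$, we get $\mu(p,q_c,\rho)\asymp\rho-\rho_0$. Theorem 1 gives the result. ∎
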